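\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Crit}{Crit}
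\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Mirror symmetry for toric hypersurfaces of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry for closed hypersurfaces of sufficiently high degree in any smooth projective toric variety of dimension at least three. For every K\"ahler class inherited from the ambient variety, the split-closed Fukaya category of the hypersurface is a category of matrix factorizations of the Hori--Vafa superpotential, which needs no correction beyond a constant rescaling of its coefficients. The proof starts from mirror symmetry for the open part of the hypersurface. A rigidity theorem, governed by the Newton polytope, then shows that the effect of compactifying is determined at first order.
\end{abstract}

\maketitle
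\tableofcontents

\section{Introduction}

A basic prediction of homological mirror symmetry \cite{HV,KKOY,GKR,AAK} is that the Fukaya category of a hypersurface $H$ in a toric variety $V$ is a category of matrix factorizations on a toric Calabi--Yau variety. Let $V$ be smooth and projective of dimension $n$, with primitive ray generators $\nu_\rho\in\ZZ^n$ and toric divisors $V_\rho$. Let $H$ be a smooth member of an ample linear system $|L|$, with polytope
$$
\Delta=\{u\in\RR^n\mid \ell_\rho(u):=\langle u,\nu_\rho\rangle+\lambda_\rho\geq0\text{ for all }\rho\}.
$$
The cone over $\Delta\times\{1\}$ defines an affine toric variety $\overline Y$ of dimension $n+1$, on which the affine functions $1$ and $\ell_\rho$ give monomials $z_0$ and $z_\rho$. The mirror of $H$ is a crepant resolution $Y\to\overline Y$ with the superpotential
$$
W_b=z_0+\sum_\rho b_\rho z_\rho,
$$
whose coefficients record the K\"ahler class.

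The term $z_0$ alone is mirror to the open part $X=H\cap(\CC^\times)^n$. If $\Delta$ is the unit simplex, then $X$ is the pair of pants and $(Y,z_0)=(\mathbb A^{n+1},x_1\cdots x_{n+1})$. Gammage and Nadler \cite{GN} studied this case, together with its grading by $H_1(X)$, as the first step of a theory in all dimensions. Gammage and Shende \cite{GS} then treated the open part for general polytopes.

For the closed hypersurface, the prediction has been established for curves \cite{Se2,Ef}, for Calabi--Yau and Fano hypersurfaces in projective space \cite{Se3,Sh1,Sh2}, and for a large class of Calabi--Yau hypersurfaces in toric varieties \cite{GHHPS}; see also \cite{BH}. Apart from curves, these results concern degrees at most the anticanonical one. Here we treat all sufficiently high degrees, in every $V$. The hypersurfaces in question are of general type, and the critical loci of their mirrors are in general not isolated.

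\subsection{Symplectic geometry}

Let $n\geq3$ and put $K=L+K_V$. Write $\NE$ for the monoid of integral points of the Mori cone of $V$. A member of $|L|$ is \emph{transverse} if it is transverse to all toric strata.

\begin{defn}\label{def:ample}
The line bundle $L$ is \emph{sufficiently ample} if
\begin{enumerate}
\item $L\cdot\beta\geq n+1$ and $K\cdot\beta\geq n+1$ for all nonzero $\beta\in\NE$;
\item some transverse member of $|L|$ contains no rational curve.
\end{enumerate}
\end{defn}

Every sufficiently large power of an ample line bundle has these properties. This is clear for (1). For (2), the general member is Kobayashi hyperbolic by \cite{Br}.

Let $\omega$ be the restriction to $H$ of a K\"ahler form on $V$. Up to symplectomorphism, $(H,\omega)$ depends only on $L$ and $[\omega]$, so we take $H$ as in (2). Write $D=\bigcup D_\rho$, with $D_\rho=H\cap V_\rho$. We use a generic compatible almost complex structure $J$ which agrees with the given one on a small neighborhood of $D$. It has no holomorphic spheres (Lemma~\ref{lem:J}).

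\begin{defn}
The \emph{Fukaya category} $\cF(H,\omega)$ is the $\ZZ/2$-graded $A_\infty$ category over the Novikov field $\Lambda=\CC((q^\RR))$ whose objects are the closed oriented spin Lagrangians bounding no nonconstant $J$-holomorphic disk.
\end{defn}

No virtual techniques are needed to define this category. Its subcategory on Lagrangian spheres in $X$ comes from a deformation over $R=\CC[r_\rho]$ of their Fukaya category in $X$, in which $r_\rho$ counts intersections with $D_\rho$.

\begin{prop}[Proposition~\ref{prop:full} below]
On the vanishing cycles of $X$, this deformation is nontrivial to first order in each variable $r_\rho$.
\end{prop}

The reason is that there are two spheres which are not isomorphic in $X$ but become isotopic once $D_\rho$ is put back.

\subsection{Combinatorics}

The category of vanishing cycles in $X$ is graded by degree and by a weight in $\ZZ^n$. In each weight, its Hochschild cohomology lies in a band of degrees determined by the support function of $\Delta$. In Section~\ref{sec:comb} we isolate the properties of this cohomology that we need, under the name \emph{$\Delta$-category}.

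\begin{theorem}[Theorem~\ref{thm:rigid} below]
Consider graded deformations of a $\Delta$-category which are nontrivial to first order in each variable. Any two become isomorphic after rescaling the variables and adjoining the monomials $r^\beta$, $\beta\in\NE$.
\end{theorem}

The obstruction groups of higher order do not vanish. Their classes are instead removed by the first-order terms, whose Gerstenhaber brackets form a Koszul complex on each cone of the fan of $V$.

\subsection{Mirror symmetry}

Let $Y\to\overline Y$ be any projective toric crepant resolution, possibly by a Deligne--Mumford stack. Let $\MF_0(Y,W_b)$ be the split-closed category of matrix factorizations over $\Lambda$ supported on the preimage of the torus-fixed point of $\overline Y$.

\begin{theorem}[Theorem~\ref{thm:hms} below]
Let $V$ be a smooth projective toric variety of dimension $n\geq3$, let $L$ be sufficiently ample, and let $[\omega]=\sum a_\rho[D_\rho]$ be the restriction of any K\"ahler class. There are constants $c_\rho\in\CC^\times$ and an equivalence
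$$
D^\pi\cF(H,\omega)\simeq\MF_0\Big(Y,\ z_0+\sum_\rho c_\rho q^{a_\rho}z_\rho\Big).
$$
\end{theorem}

\begin{example}
For a hypersurface of multidegree $(d_1,\dots,d_n)$ in $(\mathbb P^1)^n$, the variety $\overline Y$ is cut out by the equations $x_iy_i=z_0^{d_i}$. The superpotential is $z_0+\sum(b_ix_i+b_i'y_i)$.
\end{example}

The strategy of deforming from the complement of a divisor is due to Seidel \cite{Se3}. Its use with gradings and finite determinacy comes from \cite{Se2,Ef,Sh1}. The closest earlier work is that of Ganatra, Hanlon, Hicks, Pomerleano and Sheridan \cite{GHHPS}, who start from \cite{GS} and control the deformation through symplectic cohomology in the Calabi--Yau case. Our Koszul complex is suggested by the description of quantum cohomology as a deformation of symplectic cohomology in \cite{BSV}. The final generation step is the argument of Ganatra \cite{G2} and Sanda \cite{Sa}.

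\begin{remark}
We do not determine the constants $c_\rho$. Changing them amounts to twisting the Fukaya category by a $B$-field. We also make no claim about the degrees between the anticanonical one and those of Definition~\ref{def:ample}.
\end{remark}

\subsection{Notation and conventions}

Throughout, $L$ is sufficiently ample and $m=n-1=\dim_\CC H$. The polytope $\{\ell_\rho\geq1\}$ of $K$ is smooth with edges of length at least $n+1$, so it has an interior lattice point. We take this point as the origin, so that
$$
\lambda_\rho\geq2\qquad\text{for all }\rho.
$$
We write $\Coh$ and $\Perf$ for the dg categories of bounded coherent and perfect complexes, $D^\pi$ for the split-closed triangulated envelope, and $\cW$ for the split-closed wrapped Fukaya category over $\CC$.

\medskip
\begin{center}
\begin{tabular}{l|l}
\hline
$\Xi$ & Set of rays of the fan of $V$\\
$w(k)$, $|k|$, $\delta(k)$ & $\sum k_\rho\nu_\rho$, $\sum k_\rho$, $\sum(\lambda_\rho-1)k_\rho$, for $k\in\ZZ^\Xi$\\
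$h$ & Function linear on each cone, with $h(\nu_\rho)=\lambda_\rho$\\
$R$ & $\CC[r_\rho]$, with $r_\rho$ of degree $2-2\lambda_\rho$ and weight $-\nu_\rho$\\
$CC^j_w$, $HH^j_w$ & Hochschild cochains and cohomology of degree $j$, weight $w$\\
$P$, $Z$ & Toric stack of a triangulation of $\partial\Delta$, and its boundary\\
\hline
\end{tabular}
\end{center}

\section{Combinatorial $A$-model}\label{sec:comb}

\subsection{Exponents}

Intersection numbers with the divisors $V_\rho$ identify $H_2(V)$ with the kernel of $w:\ZZ^\Xi\to\ZZ^n$. On this kernel, $\delta(\beta)=K\cdot\beta$. Set
$$
Q=\ZZ_{\geq0}^\Xi+\NE\subset\ZZ^\Xi.
$$
Call $v\in\ZZ^\Xi_{\geq0}$ \emph{flat} if its support spans a cone of the fan. Since the fan is smooth and complete, $w$ is a bijection from the flat vectors to $\ZZ^n$.

\begin{lemma}\label{lem:Q}
Each $k\in Q$ is uniquely $v+\beta$ with $v$ flat and $\beta\in\NE$. The \emph{level} $\lev(k)=K\cdot\beta$ satisfies
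$$
\lev(k+k')\geq\lev(k)+\lev(k'),
$$
with equality exactly when $v+v'$ is flat. The function $\delta$ is positive on $Q\setminus0$ and has finite fibers on $Q$.
\end{lemma}

\begin{proof}
Let $k\in\ZZ^\Xi_{\geq0}$ and let $v$ be flat with $w(v)=w(k)$. If $\sum a_\rho V_\rho$ is nef, the piecewise linear function with values $a_\rho$ at $\nu_\rho$ is convex, so $\sum a_\rho v_\rho\leq\sum a_\rho k_\rho$. Thus $k-v\in\NE$, which proves the first claim. Applying this to $v+v'$ proves the second, since $K$ is ample. The last follows from $\delta(k)=\delta(v)+K\cdot\beta$.
\end{proof}

\subsection{$\Delta$-categories}

A \emph{weighted category} is a minimal $\ZZ$-graded $A_\infty$ category over $\CC$, with finitely many objects and finite-dimensional morphism spaces, together with a second grading by weights in $\ZZ^n$ which all operations preserve. Its Hochschild cohomology is the product of its weight spaces.

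\begin{defn}\label{def:delta}
A \emph{$\Delta$-category} is a weighted category in which every object has endomorphism algebra $H^*(S^m)$, placed in weight zero, and whose Hochschild cohomology satisfies the following.
\begin{enumerate}
\item $HH^j_w=0$ unless $2h(w)\leq j\leq2h(w)+m$.
\item $\dim HH^1=n$, and each $HH^{2\lambda_\rho}_{\nu_\rho}$ is one-dimensional.
\item Let $\tau_\rho$ span $HH^{2\lambda_\rho}_{\nu_\rho}$. If $v$ is flat and $v_\rho>0$, then multiplication by $\tau_\rho$ is a bijection $HH^*_{w(v)}\to HH^*_{w(v)+\nu_\rho}$.
\end{enumerate}
\end{defn}

For $v$ flat, the \emph{reduced degree} of a class in $HH^j_{w(v)}$ is $j-2\delta(v)$. By (1), it lies between $2|v|$ and $2|v|+m$. Write $e_\rho$ for the standard basis of $\ZZ^\Xi$.

\begin{lemma}\label{lem:koszul}
For any choice of the generators $\tau_\rho$, the formula
$$
\partial x=\sum_{\rho\,:\,v+e_\rho\ \mathrm{flat}}[\tau_\rho,x],\qquad x\in HH^*_{w(v)},
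$$
defines a differential of reduced degree one on $\bigoplus_{v\ \mathrm{flat}}HH^*_{w(v)}$. Its cohomology vanishes in reduced degrees greater than $2m$.
\end{lemma}

\begin{proof}
The operators $\partial_\rho=[\tau_\rho,-]$ are odd derivations of the cup product. If $\rho$ and $\rho'$ lie in a common cone, then $[\tau_\rho,\tau_{\rho'}]$ has degree $2h(\nu_\rho+\nu_{\rho'})-1$, so it vanishes by (1). Hence $\partial_\rho$ commutes with multiplication by $\tau_{\rho'}$ and anticommutes with $\partial_{\rho'}$. In particular $\partial^2=0$.

Filter the complex by the size of the support of $v$. The associated graded complex is a sum, over the sets $I$ spanning a cone, of complexes $F_I$ with differential $\sum_{\rho\in I}\partial_\rho$. By (3),
$$
F_I=\CC[\tau_\rho\mid\rho\in I]\otimes G,\qquad G=HH^*_{\sum_{\rho\in I}\nu_\rho},
$$
and $\partial_\rho=\tau_\rho\otimes\iota_\rho$ for anticommuting operators $\iota_\rho$ of degree $-1$ on $G$.

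A linear function $\xi$ on $\ZZ^n$ acts as a derivation of the category, multiplying morphisms of weight $w$ by $\xi(w)$. This gives a class $\xi\in HH^1_0$ whose bracket acts on $HH^*_w$ by $\pm\xi(w)$. For $\rho\in I$ choose $\xi_\rho$ dual to the vectors $\nu_{\rho'}$, $\rho'\in I$. By the Leibniz rule, the anticommutator of $\iota_\rho$ with multiplication by $\xi_{\rho'}$ is $\pm1$ if $\rho=\rho'$, and $0$ otherwise. Thus $G$ is a module over a Clifford algebra, and
$$
G=\textstyle\bigwedge[\xi_\rho\mid\rho\in I]\otimes G_0,\qquad G_0=\bigcap_{\rho\in I}\ker\iota_\rho.
$$
So $F_I$ is the tensor product of $G_0$ with the Koszul resolution of $\CC$, and its cohomology is $G_0$.

The reduced degrees of $G$ lie in $[2|I|,2|I|+m]$. Those of $G_0$ therefore lie in $[2|I|,|I|+m]$. This interval is empty unless $|I|\leq m$, and then it ends at or below $2m$.
\end{proof}

\subsection{Rigidity}

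A \emph{deformation} $\cA_R$ of a weighted category $\cA$ is an $R$-linear $A_\infty$ structure on $\cA\otimes R$, compatible with degrees and weights, which reduces to that of $\cA$ at $r=0$. The coefficient of $r_\rho$ defines its \emph{first-order class} in $HH^{2\lambda_\rho}_{\nu_\rho}$. We call the deformation \emph{full} if all these classes are nonzero.

\begin{theorem}\label{thm:rigid}
Let $\cA$ be a $\Delta$-category.
\begin{enumerate}
\item If the first-order class of a deformation for $r_\rho$ vanishes, then the deformation over $\CC[r_\rho]$ obtained by setting the other variables to zero is trivial.
\item Any two full deformations of $\cA$ become isomorphic over $\CC[Q]$, after a substitution $r_\rho\mapsto c_\rho r_\rho$ with $c_\rho\in\CC^\times$ in one of them.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the shifted dg Lie algebra
$$
\fg^j=\prod_{k\in Q\setminus0}r^k\,CC^{j+2\delta(k)}_{w(k)}(\cA),
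$$
with Hochschild differential $d$. It is pronilpotent by Lemma~\ref{lem:Q}. Deformations give Maurer--Cartan elements of $\fg^2$, and $\exp(\fg^1)$ acts on these by gauge transformations.

An element of $\fg^1$ has no component of arity zero. Indeed, such a component is an endomorphism of an object, which forces $w(k)=0$; then $k\in\NE$ and the degree $1+2K\cdot k$ exceeds $m$. Moreover, in each arity only finitely many $k$ occur, because the morphism spaces have bounded degree. So gauge transformations are $A_\infty$ isomorphisms defined over $\CC[Q]$ itself.

Let $\fg_{\geq l}$ be the ideal of terms of level at least $l$. The quotient $\fg/\fg_{\geq1}$ is indexed by the flat vectors $v\neq0$ and graded by $|v|$. Its second cohomology consists of classes of reduced degree $2$, so it is concentrated in $|v|=1$. By induction on $|v|$, two Maurer--Cartan elements with the same first-order classes are gauge equivalent modulo $\fg_{\geq1}$. The same induction, using only the multiples of $e_\rho$, proves (1).

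For (2), let $\alpha$ and $\alpha'$ be the two Maurer--Cartan elements. Rescale so that they have the same first-order classes $\tau_\rho$. By the above, we may assume that $\alpha\equiv\alpha'$ modulo $\fg_{\geq l}$ for some $l\geq1$. Their difference is then a $2$-cocycle in the complex
$$
\big(\fg_{\geq l}/\fg_{\geq l+1},\ d+[\alpha,-]\big).
$$
If it is exact, a gauge transformation in $\exp(\fg^1_{\geq l})$ makes $\alpha\equiv\alpha'$ modulo $\fg_{\geq l+1}$. The product of these transformations converges. So it suffices to show that this complex has no cohomology in degree $2$.

By Lemma~\ref{lem:Q}, the complex is a sum over the classes $\beta\in\NE$ with $K\cdot\beta=l$. The summand for $\beta$ is a product indexed by the exponents $v+\beta$ with $v$ flat. A term of $\alpha$ with exponent $k$ acts on the factor indexed by $v+\beta$ only if both $k$ and $k+v$ are flat. Filter the summand by $|v|$. The first page of the resulting spectral sequence is the complex of Lemma~\ref{lem:koszul}, and total degree $2$ corresponds to reduced degree
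$$
2+2K\cdot\beta>2m.
$$
Hence the second page vanishes in total degree $2$. The filtration starts at $|v|=0$ and is complete, so the cohomology vanishes in degree $2$ as well.
\end{proof}

\subsection{Recovering the weights}

The equivalence of \cite{GS} is stated without weights. The following lemma shows that they can be matched afterwards. By \emph{shifting weights} we mean choosing $w_i\in\ZZ^n$ for each object $i$, and adding $w_j-w_i$ to the weights of morphisms from $i$ to $j$.

\begin{lemma}\label{lem:weights}
Let $\cA$ be a $\Delta$-category, and let $\cB$ be a weighted category with $HH^{2\lambda_\rho}_{\nu_\rho}(\cB)\neq0$ for all $\rho$. Suppose that $\cA$ and $\cB$ are isomorphic as $\ZZ$-graded $A_\infty$ categories. Then, after shifting weights, there is an isomorphism $\cB\to\cA$ taking weight $w$ to weight $gw$, where $g\in GL_n(\ZZ)$ permutes the pairs $(\nu_\rho,\lambda_\rho)$.
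\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of $\ZZ$-graded $A_\infty$ automorphisms of $\cA$ which fix the objects. It is a proalgebraic group, and passing to the linear term has prounipotent kernel. The two weight gradings give homomorphisms from $n$-dimensional tori $T_\cA$ and $T_\cB$ to $\Gamma$. By the Levi decomposition \cite{HM} and the conjugacy of maximal tori, we may change the isomorphism so that both land in one maximal torus $T$. An element of $T$ is determined by its linear term.

Let $T_0\subset\Gamma$ be the torus which multiplies morphisms from $i$ to $j$ by $t_j/t_i$, for $t_i\in\CC^\times$. It is central, so $T_0\subset T$, and it acts trivially on $HH^*$. An element of $\Lie T$ is a Hochschild $1$-cocycle. If it is exact, its linear term is the commutator with a collection of degree zero endomorphisms. These are scalars, so the element lies in $\Lie T_0$. Therefore
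$$
\dim T/T_0\leq\dim HH^1=n.
$$
Both $T_\cA$ and $T_\cB$ act faithfully on $HH^*$, since the $\nu_\rho$ generate $\ZZ^n$. So both map isomorphically to $T/T_0$. Under the resulting identification of $T_\cA$ with $T_\cB$, their actions differ by a homomorphism to $T_0$, which we remove by shifting weights. This gives an isomorphism and an element $g\in GL_n(\ZZ)$.

Now $HH^{2\lambda_\rho}_{g\nu_\rho}(\cA)\neq0$, so $h(g\nu_\rho)\leq\lambda_\rho$. The polytope $\{h\leq1\}$ has vertices $\nu_\rho/\lambda_\rho$, so $g$ maps it into itself. As $g$ preserves volume, it permutes these vertices. The vectors $\nu_\rho$ are primitive, and the claim follows.
\end{proof}

\section{Mirror symmetry}

\subsection{Landau--Ginzburg $B$-model}

Any two projective toric crepant resolutions of $\overline Y$ are related by crepant wall-crossings in a variation of GIT. These induce equivalences of matrix factorization categories \cite{BFK} which are linear over $\cO(\overline Y)$, and hence preserve supports. So $\MF_0(Y,W_b)$ does not depend on $Y$, and we may choose a convenient resolution.

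Fix a coherent triangulation of $\partial\Delta$. The cones over its simplices, with its vertices $u$ as stacky generators, define a smooth projective toric stack $P$. Let $x_u$ be the homogeneous coordinates of $P$, put $\sigma=\prod x_u$, and let $Z=\{\sigma=0\}$ be the toric boundary. We take $Y$ to be the total space $\pi:K_P\to P$, with fiber coordinate $p$. Then
$$
z_0=p\sigma,\qquad z_\rho=p^{\lambda_\rho}\prod_ux_u^{\ell_\rho(u)}.
$$
The preimage of the fixed point of $\overline Y$ is the zero section $i:P\to Y$.

\begin{lemma}\label{lem:crit}
For every $b\in(\Lambda^\times)^\Xi$, the set $\Crit(W_b)\cap P$ is open and closed in $\Crit(W_b)$.
\end{lemma}

\begin{proof}
Consider a torus orbit of $Y$ which is neither the open orbit nor contained in $P$. It corresponds to a simplex of $\partial\Delta$. On it, $W_b$ restricts to $\sum b_\rho z_\rho$, summed over the facets containing that simplex. Since $\Delta$ is simple, these monomials are independent characters, so the restriction has no critical points.

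It remains to show that the critical locus in the open orbit is closed in $Y$. There the critical point equations are
$$
\sum_\rho b_\rho z_\rho\,\nu_\rho=0,\qquad z_0+\sum_\rho\lambda_\rho b_\rho z_\rho=0.
$$
Suppose that an arc of solutions has a limit in the toric boundary. Along it, $z_0$ and $z_\rho$ vanish to orders $s$ and $s\ell_\rho(u)$, for some $s>0$ and $u\in\Delta$. Let $\mu=\min_\rho\ell_\rho(u)$. The second equation gives $\mu\leq1$. The first shows that the $\nu_\rho$ with $\ell_\rho(u)=\mu$ are linearly dependent. But these are the normals to the facets through $u$ of the polytope $\{\ell_\rho\geq\mu\}$. That polytope is simple, because $L+\mu K_V$ is ample for $0\leq\mu\leq1$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:smooth}
The category $\MF_0(Y,W_b)$ is smooth and proper. If $E_1,\dots,E_N$ generate $\Coh(P)$, then the objects $i_*E_j$ split-generate it.
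\end{prop}

\begin{proof}
By Lemma~\ref{lem:crit}, $P$ has an open neighborhood $U$ in which the critical locus is contained in $P$. Then $\MF_0(Y,W_b)$ is the split-closure of $\MF(U,W_b)$, and it is split-generated by coherent sheaves supported on $P$ \cite{Or}. Such sheaves are filtered by pushforwards from $P$. Finally, matrix factorizations on a smooth Deligne--Mumford stack with proper critical locus form a smooth and proper category \cite{Pr}.
\end{proof}

\subsection{Graded version}

Give $p$ degree $2$, and let the dense torus $T_P$ of $P$ act on $Y$ preserving $z_0$. Then $z_\rho$ has degree $2\lambda_\rho$ and weight $\nu_\rho$. So $W_r=z_0+\sum r_\rho z_\rho$ has degree $2$ and weight $0$ over $R$.

Let $E_1,\dots,E_N$ be a full exceptional collection in $\Coh(P)$. Each $E_j$ admits a $T_P$-equivariant structure, by the following argument of \cite{Po}. Since $E_j$ is exceptional, the family of its translates is constant up to a line bundle on $T_P$, which is trivial. A trivialization normalized at the identity satisfies the cocycle condition, because an invertible function on $T_P\times T_P$ equal to $1$ on both factors is $1$. There are no higher conditions, as the negative self-extensions vanish. We represent $E_j$ by a bounded complex of equivariant vector bundles.

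Let $M_j$ be the tensor product of $\pi^*E_j$ with the factorization
$$
\pi^*K_P^{-1}\xrightarrow{\ p\ }\cO_Y\xrightarrow{\ W_r/p\ }\pi^*K_P^{-1}.
$$
It represents $i_*E_j$. Let $\mathcal C_R$ be the dg category over $R$ on these objects, with morphisms computed by the \v Cech complex of the toric affine cover.

\begin{prop}\label{prop:B}
There is a weighted category $\cB$ with a full deformation $\cB_R$ such that:
\begin{enumerate}
\item as a $\ZZ$-graded category, $\cB$ is quasi-isomorphic to the full subcategory of $\Perf(Z)$ on the objects $E_j|_Z$;
\item for every $b\in(\Lambda^\times)^\Xi$, the specialization $\cB_b$ at $r=b$ satisfies $D^\pi\cB_b\simeq\MF_0(Y,W_b)$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $\hom(M_j,M_{j'})\to\hom(M_j,i_*E_{j'})$ is a quasi-isomorphism, both over $R$ and after any specialization. Since $\lambda_\rho\geq2$, the restriction of $W_r/p$ to $P$ is $\sigma$. So the target is independent of $r$. The cohomology of $\mathcal C_R$ is therefore free of finite rank over $R$, and commutes with specialization. Hence $\mathcal C_R$ has a minimal model $\cB_R$ over $R$, compatible with degrees and weights, which specializes to a minimal model at each $b$. Together with Proposition~\ref{prop:smooth} this gives (2).

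Let $\cB$ be the reduction at $r=0$. Kn\"orrer periodicity \cite{Hi} identifies the graded factorizations of $z_0=p\sigma$ with $\Coh(Z)$. Up to a common shift and twist, it takes $M_j|_{r=0}$ to $E_j|_Z$. This gives (1).

The differential of $M_j$ has the form $d_0+\sum r_\rho d_\rho$, where $[d_0,d_\rho]=z_\rho\cdot\mathrm{id}$. The first-order class for $r_\rho$ is represented by the cochain $[d_\rho,-]$. This is cohomologous, up to sign, to the cochain $z_\rho\cdot\mathrm{id}$ of arity zero. The objects $E_j|_Z$ split-generate $\Perf(Z)$, since pushforward of quasicoherent complexes from $Z$ to $P$ is conservative. Moreover $\Coh(Z)$ lies between $\Perf(Z)$ and its category of modules. So by \cite{LV}, restriction gives isomorphisms
\begin{equation}\label{eq:HH}
HH^*(\Coh(Z))\cong HH^*(\Perf(Z))\cong HH^*(\cB).
\end{equation}

It therefore suffices to find one factorization of $z_0$ on which $z_\rho$ is not null-homotopic. Choose an edge $uu'$ of the triangulation inside the facet $\ell_\rho=0$, and take the factorization $(x_u,z_0/x_u)$. At the general point of $\{x_u=x_{u'}=0\}$ its differential vanishes, whereas $z_\rho$ does not.
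\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $\cA$ be a $\Delta$-category. Suppose that, as a $\ZZ$-graded category, it is quasi-isomorphic to the full subcategory of $\Perf(Z)$ on the restriction of a full exceptional collection of $\Coh(P)$. Then for every full deformation $\cA_R$ there is $c\in(\CC^\times)^\Xi$ such that
$$
D^\pi\cA_b\simeq\MF_0(Y,W_{cb})\qquad\text{for all }b\in(\Lambda^\times)^\Xi.
$$
\end{theorem}

\begin{proof}
Take $\cB$ and $\cB_R$ from Proposition~\ref{prop:B}, and apply Lemma~\ref{lem:weights}. The resulting $g$ is a symmetry of $\Delta$. Transporting the triangulation by this symmetry replaces $Y$ by another resolution of the same kind, so we may assume $g=1$. Then $\cB\cong\cA$ as weighted categories, and $\cB_R$ becomes a second full deformation of $\cA$. By Theorem~\ref{thm:rigid}, it is isomorphic to $\cA_R$ over $\CC[Q]$ after a substitution $r_\rho\mapsto c_\rho r_\rho$. Specialize along $\CC[Q]\to\Lambda$, $r^k\mapsto b^k$.
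\end{proof}

\section{Symplectic geometry}

We now show that Theorem~\ref{thm:main} applies to a category of vanishing cycles in $H$, and that these split-generate the Fukaya category.

\subsection{The open hypersurface}

Let $H$ be transverse and $X=H\setminus D$. By translating the moment polytope, we can write $[\omega]=\sum a_\rho[D_\rho]$ with all $a_\rho>0$. Then $\omega|_X$ has an exhausting potential with logarithmic poles along $D$ and compact critical set. This makes $X$ an open subset of a Weinstein manifold, its completion. Up to deformation, the completion depends only on $\Delta$. We grade it using the residue of $d\log y_1\cdots d\log y_n/f$, where $f(y)$ is the Laurent polynomial defining $X$. This volume form vanishes to order $\lambda_\rho-1$ along $D_\rho$.

\begin{theorem}[Gammage--Shende \cite{GS}, Zhou \cite{Zh}]\label{thm:GS}
There is a Laurent polynomial $f$ with Newton polytope $\Delta$, nondegenerate at infinity, and there are $\ZZ$-graded equivalences
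$$
\cW(X)\simeq\Coh(Z),\qquad\cW((\CC^\times)^n,f)\simeq\Coh(P),
$$
where $X$ is identified with a general fiber of $f$. They take the Orlov functor to the pushforward along $Z\to P$.
\end{theorem}

Since the origin is interior to $\Delta$, a small perturbation of $f$ is a Lefschetz fibration. A distinguished collection of its thimbles is exceptional and generates \cite{Se1,GPS}. An adjoint of the Orlov functor takes each thimble to its vanishing cycle \cite{Sy}. On the other side, the two adjoints of pushforward agree with restriction to $Z$ up to a shift and a twist by $\cO_P(Z)$. We thus obtain Lagrangian spheres $S_1,\dots,S_N$ and a full exceptional collection $E_1,\dots,E_N$ of $\Coh(P)$ such that
\begin{equation}\label{eq:spheres}
S_j\ \text{corresponds to}\ E_j|_Z.
\end{equation}
Using the negative Liouville flow, we place these spheres inside $X$ itself.

Since $m\geq2$, every Lagrangian sphere in $X$ is exact and admits a grading. It also lifts to the $\ZZ^n$-cover induced from the universal cover of $(\CC^\times)^n$. A choice of lifts assigns weights to the generators of all Floer complexes.

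\begin{prop}\label{prop:isdelta}
Let $\cS$ be a finite set of Lagrangian spheres in $X$ containing $S_1,\dots,S_N$. A minimal model $\cA(\cS)$ of their Fukaya category is a $\Delta$-category. Restriction to $S_1,\dots,S_N$ is an isomorphism on its Hochschild cohomology.
\end{prop}

\begin{proof}
A closed Lagrangian has finite-dimensional Floer cohomology with every object of $\cW(X)$, so it corresponds to a perfect complex. By \eqref{eq:spheres}, both $\cS$ and $\{S_j\}$ therefore split-generate $\Perf(Z)$. This proves the last claim. The closed-open map of a Weinstein manifold is an isomorphism \cite{G1,GPS}. With \eqref{eq:HH}, we get a ring isomorphism
$$
SH^*(X)\cong HH^*(\cW(X))\cong HH^*(\cA(\cS)).
$$
It takes the class of an orbit in $H_1((\CC^\times)^n)=\ZZ^n$ to the weight.

By \cite[Theorem 1.1]{GP}, there is a multiplicative spectral sequence converging to $SH^*(X)$ with first page
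$$
\bigoplus_{v\ \mathrm{flat}}H^*(B_I)\,t^v,\qquad I=\operatorname{supp}v.
$$
Here $B_I$ is the normal torus bundle, of rank $|I|$, over the open stratum of $\bigcap_{\rho\in I}D_\rho$, and $B_\emptyset=X$. The symbol $t^v$ stands for orbits winding $v_\rho$ times around $D_\rho$. It has degree $2\sum\lambda_\rho v_\rho=2h(w(v))$ and weight $w(v)$. For $\rho\in I$, the product satisfies $t^{e_\rho}\cdot xt^v=xt^{v+e_\rho}$.

Different $v$ have different weights, so the spectral sequence degenerates, and each summand is a weight space of $SH^*(X)$. We can now check Definition~\ref{def:delta}. The open stratum is empty or affine of dimension $m-|I|$, so $H^*(B_I)$ lies in degrees $0,\dots,m$. This gives (1). The formula for the product gives (3). By the Lefschetz theorem for nondegenerate hypersurfaces in tori \cite{DK}, and since $n\geq3$, we have $\dim H^1(X)=n$ and the open stratum of $D_\rho$ is connected. This gives (2).
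\end{proof}

\subsection{Spheres on either side of a divisor}

Let $X_\rho=H\setminus\bigcup_{\rho'\neq\rho}D_{\rho'}$. We may also represent $[\omega]$ with $a_\rho=0$ and all other coefficients positive. So $X_\rho$ too has an exhausting potential and a Weinstein completion.

\begin{lemma}\label{lem:pair}
For each $\rho$ there are Lagrangian spheres $S_\rho^\pm\subset X$ which are isomorphic in the $\ZZ/2$-graded exact Fukaya category of $X_\rho$, but not in that of $X$.
\end{lemma}

\begin{proof}
We may vary $H$ among transverse members, and $\omega$ within its class. Indeed, along such a path, Moser's theorem and the negative Liouville flow carry two given spheres to two families of spheres in the varying $X$. These are also families of spheres in the varying $X_\rho$. The completions of $X$ and of $X_\rho$ each form a trivial family. In both, the families of spheres become Lagrangian isotopies, which are Hamiltonian because $m\geq2$.

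Choose a toric chart $\CC^n$ of $V$ in which $V_\rho=\{y_1=0\}$. The edges of $\Delta$ have length at least $2$, so in this chart every quadratic polynomial is a section of $L$. Deform the K\"ahler form so that it is a multiple of the standard form near $(0,1,\dots,1)$. For small $\epsilon>0$, consider the quadric
$$
y_1^2+\sum_{j\geq2}(y_j-1)^2=\epsilon^2.
$$
A short embedded path $\gamma\subset\CC$ from $-\epsilon$ to $\epsilon$ defines a Lagrangian matching sphere
$$
S_\gamma=\Big\{y_1\in\gamma,\quad(y_j-1)_{j\geq2}\in\sqrt{\epsilon^2-y_1^2}\cdot S^{m-1}\Big\}.
$$
Let $S^\pm$ be given by the upper and lower semicircles. They avoid the toric boundary. Isotoping one path to the other, across the origin, gives a Lagrangian isotopy meeting no toric divisor except $V_\rho$. The two spheres meet transversely in two points $x$ and $x'$. A loop running from $x$ to $x'$ in $S^+$ and back in $S^-$ has class $\pm\nu_\rho$. All these properties persist, by parallel transport, when the quadric is slightly perturbed to a transverse member of $|L|$.

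Suitably oriented, $S^+$ and $S^-$ are thus isomorphic in $X_\rho$. In $X$, the generators $x,x'$ of $CF^*(S^+,S^-)$ have different weights. Let $\bar x,\bar x'$ be the dual generators of $CF^*(S^-,S^+)$. The products $\bar xx'$ and $\bar x'x$ have nonzero weight, while $\bar xx$ and $\bar x'x'$ have degree $m$. So the identity of $S^+$ does not factor through $S^-$.
\end{proof}

\subsection{The closed hypersurface}

Now let $H$ be transverse with no rational curves. Let $\cS$ consist of the spheres $S_j$ and $S_\rho^\pm$. Fix a closed neighborhood $U$ of $D$ disjoint from all of them.

\begin{lemma}\label{lem:J}
Let $J$ be generic among the compatible almost complex structures agreeing with the complex structure on $U$. Then there are no nonconstant $J$-holomorphic spheres, and no nonconstant $J$-holomorphic disks with boundary on a member of $\cS$.
\end{lemma}

\begin{proof}
If there is such a sphere or disk, then there is a somewhere injective one; for disks this is \cite{La}. It is not contained in $U$, so it is regular for generic $J$. Its intersection numbers $k_\rho$ with $D_\rho$ are nonnegative, and are not all zero because $X$ and the spheres are exact. Its boundary is null-homologous in $X$, so $w(k)=0$. Hence $k\in\NE\setminus0$ by Lemma~\ref{lem:Q}. The moduli space has dimension $2m-6-2K\cdot k$ for spheres and $m-3-2K\cdot k$ for disks. Both numbers are negative.
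\end{proof}

Fix such a $J$. The category $\cF(H,\omega)$ is constructed as in \cite{Se1}, keeping $J$ fixed and achieving transversality by Hamiltonian perturbations, so that no bubbling occurs. For the objects of $\cS$ we choose perturbations vanishing near $D$.

A polygon with boundary on these spheres then has intersection numbers $k\in\ZZ^\Xi_{\geq0}$ with $D$. It contributes an operation which raises the weight by $w(k)$, and whose degree exceeds the usual one by $2\delta(k)$. Count it with coefficient $r^k$. For given inputs only finitely many $k$ occur, so we obtain an $A_\infty$ category over $R$. It has the following specializations.
\begin{enumerate}
\item At $r=0$, it is the exact Fukaya category of the spheres in $X$. This follows from positivity of intersections and the maximum principle near $D$.
\item At $r_\rho=1$, with the other variables zero, it is their exact Fukaya category in $X_\rho$, for the same reasons.
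\item At $r_\rho=q^{a_\rho}$, it is the full subcategory of $\cF(H,\omega)$ on $\cS$. Indeed, by Stokes' theorem the energy of a polygon is $\sum a_\rho k_\rho$ plus a difference of actions, which is absorbed by rescaling the generators.
\end{enumerate}
By homological perturbation, this category is quasi-isomorphic over $R$ to a deformation of the minimal model $\cA(\cS)$. The sums involved are finite because each $r_\rho$ has negative degree, so the three specializations are preserved. Let $\cA_R$ be the restriction of this deformation to $S_1,\dots,S_N$.

\begin{prop}\label{prop:full}
The deformation $\cA_R$ is full.
\end{prop}

\begin{proof}
Suppose that its first-order class for $r_\rho$ vanishes. By Proposition~\ref{prop:isdelta}, so does that of the deformation of $\cA(\cS)$. By Theorem~\ref{thm:rigid}(1), the specializations (1) and (2) above are then isomorphic by a functor fixing the objects. This contradicts Lemma~\ref{lem:pair}.
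\end{proof}

\begin{theorem}[Homological mirror symmetry]\label{thm:hms}
The spheres $S_1,\dots,S_N$ split-generate $\cF(H,\omega)$, and there are $c_\rho\in\CC^\times$ such that
$$
D^\pi\cF(H,\omega)\simeq\MF_0\Big(Y,\ z_0+\sum_\rho c_\rho q^{a_\rho}z_\rho\Big).
$$
\end{theorem}

\begin{proof}
Changing the representative $\sum a_\rho[D_\rho]$ changes the superpotential by the torus action, so we may assume that all $a_\rho>0$. Let $\cA_\Lambda\subset\cF(H,\omega)$ be the full subcategory on the $S_j$. By \eqref{eq:spheres} and Propositions~\ref{prop:isdelta} and~\ref{prop:full}, Theorem~\ref{thm:main} applies to $\cA_R$. Taking $b_\rho=q^{a_\rho}$, it identifies $D^\pi\cA_\Lambda$ with the right-hand side. In particular, $\cA_\Lambda$ is smooth and proper by Proposition~\ref{prop:smooth}.

Generation now follows as in \cite{G2,Sa}. We use three standard properties of the open-closed map
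$$
\mathcal{OC}:HH_*(\cA_\Lambda)\to QH^*(H).
$$
It is a map of $QH^*(H)$-modules. It takes the Mukai pairing to the Poincar\'e pairing, up to sign. Finally, if its image contains the unit, then $\cA_\Lambda$ split-generates \cite{Ab}. In the absence of bubbling, these are proved just as in the exact and monotone cases \cite{Ab,Sh2,G2}.

The Mukai pairing of a smooth and proper category is nondegenerate \cite{Shk}. So the image of $\mathcal{OC}$ is an ideal on which the Poincar\'e pairing is nondegenerate. It contains the class of a point, which is the image of the top class of $HF^*(S_1,S_1)$. It therefore contains a class with nonzero component in $H^0(H)$. As there are no holomorphic spheres, the quantum product is the cup product, and such a class is invertible. Hence the image contains the unit.
\end{proof}

\end{document}
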